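\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\def\C{\mathbb C}
\def\P{\mathbb P}
\def\O{\mathcal O}
\def\L{\mathcal L}
\def\Q{\mathcal Q}
\def\SS{\mathcal S}
\def\CC{\mathcal C}
\def\V{\mathcal V}
\def\U{\mathfrak U}
\def\G{\mathfrak G}
\def\m{\mathfrak m}
\def\La{{\textstyle\bigwedge}}
\def\lra{\longrightarrow}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SD}{SD}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title[Strange duality on an arbitrary surface]
{On strange duality for Hilbert schemes of points on an arbitrary surface}
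\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Le Potier's strange duality between the Hilbert scheme of $n$ points
and the moduli space of semistable sheaves of any rank $r$, Euler
characteristic $rn$ and sufficiently positive determinant, on every smooth
complex projective surface. In particular we find all the sections of the
determinant line bundle on this moduli space.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a smooth connected projective surface over $\C$, with canonical
bundle $K$ and a polarization $H$. Fix integers $r\ge2$, $n\ge0$, and put
$N=rn$. For a line bundle $L$, let $M$ be the moduli space of Gieseker
$H$-semistable sheaves of rank $r$, determinant $L$ and Euler characteristic
$N$. Let $X^{[n]}$ be the Hilbert scheme of $n$ points. For a vector bundle
$F$, let $F^{[n]}$ be the bundle on $X^{[n]}$ with fibre $H^0(F|_Z)$ at $Z$.

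We have $\chi(F\otimes I_Z)=0$ for $F\in M$ and $Z\in X^{[n]}$. Each of the two
spaces therefore carries a determinant line bundle defined by the other:
\[
\Theta=\det R\Gamma(F)^{-1}\ \text{ on } M,\qquad
\L=\det\,(L\oplus\O^{r-1})^{[n]}\ \text{ on } X^{[n]}.
\]
If $L\cdot H$ is large, $\Theta\boxtimes\L$ has a canonical section $\theta$,
which vanishes exactly where $H^0(F\otimes I_Z)\ne0$. It defines a linear map
\[
\SD:H^0(X^{[n]},\L)^\vee\lra H^0(M,\Theta).
\]
Le Potier's \emph{strange duality} problem \cite{LP} asks whether such maps,
for orthogonal classes on a surface, are isomorphisms (cf.\ also
\cite[Questions 1 and 2]{MO1}). The table lists the main results known to us.

\begin{center}
\begin{tabular}{|p{3.9cm}|p{3.2cm}|p{4.6cm}|}
\hline
Surface & Classes & Result\\
\hline
arbitrary & both of rank $1$ & isomorphism \cite{MO1}\\
\hline
$\P^2$ & one of rank $0$ or of height $0$ &
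isomorphism in special cases \cite{Da,Ab,Yu}\\
\hline
K3, abelian, elliptic & higher ranks &
isomorphism under numerical or genericity hypotheses \cite{MO2,BMOY,Ma}\\
\hline
$\P^2$, certain blow-ups of Hirzebruch surfaces & ranks $r$ and $1$, $L$
sufficiently positive & $\SD$ is injective \cite{BGJ,GoL}\\
\hline
\end{tabular}
\end{center}

\medskip

The last line is the closest to this paper. Bertram, Goller and Johnson
\cite{BGJ} proposed to study our map $\SD$ by means of finite Quot schemes,
and Goller and Lin \cite{GoL} proved its injectivity in that way. Their
argument uses resolutions by exceptional collections, and it does not bound
$h^0(M,\Theta)$ from above. The results in the third line rest on elliptic
fibrations and Fourier--Mukai transforms. These tools are not available on an
arbitrary surface, where $M$ may be singular and of general type.

\subsection{The results}

\begin{theorem}\label{main}
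Let $X,H,r,n$ be as above, let $L_0$ be a line bundle and $A$ an ample line
bundle on $X$. There is an integer $t_0$ such that $\SD$ is an isomorphism for
$L=L_0\otimes A^{t}$ and every $t\ge t_0$.
\end{theorem}

There is no hypothesis on the Kodaira dimension, the geometric genus or the
irregularity of $X$, and $H$ need not be generic. The theorem gives a Verlinde
formula for the actual space of sections on $M$.

\begin{corollary}\label{cor}
For $t\gg0$ the theta functions $\theta(-,Z)$, $Z\in X^{[n]}$, span
$H^0(M,\Theta)$, and
\[
h^0(M,\Theta)=\chi(X^{[n]},\L).
\]
In particular $h^0(M,\Theta)=1$ if $n=0$, and
$H^0(M,\Theta)\simeq H^0(X,L)^\vee$ if $n=1$.
\end{corollary}

The number $\chi(X^{[n]},\L)$ is given by the universal series of \cite{EGL}.
The case $n=0$ is the analogue for surfaces of a theorem of Beauville,
Narasimhan and Ramanan \cite{BNR}. Our bound $t_0$ is not effective, and we do
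not treat pairs of classes that both have rank at least two.

\subsection{The method}

The main difficulty is to bound $H^0(M,\Theta)$. Let $F$ be a vector bundle
with $\chi(F)=N+k$. Restricting a section $\varphi$ of $\Theta$ to the
subsheaves of colength $k$ of $F$, we obtain an alternating $N$-form $\omega_F$
on $H^0(F)$. Section 2 constructs these forms, also for unstable $F$. Section 3
characterizes the forms that come from $X^{[n]}$, using theorems of
Gan--Ginzburg \cite{GG} and Haiman \cite{Ha}. Section 4 shows that $\varphi$ is
determined by the forms $\omega_F$, where $F$ runs through the twists of a
family of bundles independent of $t$. For this we lower $c_2$ one unit at a time,
by restricting to the locus of sheaves that are not locally free. The use of
this locus for induction on $c_2$ goes back to Gieseker--Li \cite{GiL} and
O'Grady \cite{OG}. Section 5 combines these results.

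\section{Preliminaries}

\subsection{Sheaves with large discriminant}

Replacing $A$ by a power and treating finitely many residue classes of $t$
separately, we may assume that $A=\O(1)$ is very ample and that $L=L_0(rm)$.
The phrase ``for $m\gg0$'' refers to a bound depending only on the data already
fixed. Slopes $\mu$ are taken with respect to $H$.

For a torsion-free sheaf $F$ put
$\nu=c_1/\rk$ and $\delta=\nu^2/2-\mathrm{ch}_2/\rk$.
The discriminant $\delta$ is invariant under twists. We call $F$ \emph{good}
if it is $\mu$-stable and the trace-free part $\Ext^2(F,F)_0$ vanishes. We will
use the following theorem of \cite{GiL,OG} (cf.\ \cite[Chapters 5 and 9]{HL}).

\begin{theorem}\label{large}
There is a number $\delta_0$ such that, for every value of $c_2$ giving
$\delta\ge\delta_0$, the moduli space of $\mu$-stable sheaves of rank $r$ and
determinant $L_0$ is nonempty and irreducible, and its general point is a good
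vector bundle.
\end{theorem}

The same $\delta_0$ serves for all the determinants $L_0(rm)$. A
\emph{general} sheaf with given invariants means a general point of one of
these spaces.

We work with stacks of sheaves $F$ equipped with an isomorphism
$\det F\simeq L$. On such a stack $\Theta=\det R\Gamma(F)^{-1}$ is a line
bundle. It descends from the semistable stack to $M$, with the same sections,
because every Jordan--H\"older factor satisfies $\chi=n\cdot\rk$. The
isomorphism $\det F\simeq L$ identifies $\det R\Gamma(F\otimes^{\mathbf L}\O_Z)$
with the fibre of $\L$ at $Z$. For $m\gg0$ the complex $R\Gamma(F\otimes I_Z)$
is locally a square matrix in degrees $0,1$, and $\theta$ is its determinant.

\subsection{Extension to unstable sheaves}

The \emph{spread} of a torsion-free sheaf is $\mu_{\max}-\mu_{\min}$. Fix
$\ell\ge0$. Let $\U$ be the stack of torsion-free sheaves of rank $r$,
determinant $L$, Euler characteristic $N$ and spread at most $\ell$. Their
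discriminant $\delta$ tends to infinity with $m$.

\begin{proposition}\label{extend}
For $m\gg0$ the stack $\U$ is integral and $H^0(\U,\Theta)=H^0(M,\Theta)$.
\end{proposition}

\begin{proof}
Here $O(1)$ denotes a quantity bounded in terms of $X,H,r,\ell$. Put
$D=\chi(\O)-\chi(F,F)$ for $F\in\U$. The versal deformation space of $F$ with
fixed determinant is defined in $\Ext^1(F,F)_0$ by $\ext^2(F,F)_0$ equations
(\cite{Ar}, \cite[\S4.5]{HL}). So every component of $\U$ has dimension at
least $D$, and $\U$ is a local complete intersection if $\dim\U=D$.

If $F$ is not $\mu$-stable, there is an exact sequence
$0\to F_1\to F\to F_2\to0$ of nonzero torsion-free sheaves with
$\mu(F_1)\ge\mu(F)$. All the Harder--Narasimhan slopes of $F_1$ and $F_2$ are
$\mu(F)+O(1)$. The Le Potier--Simpson estimate \cite[\S3.3]{HL} and Serre
duality show that $\Hom(F_i,F_j)$ and $\Ext^2(F_i,F_j)$ have dimension $O(1)$.
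Hence such sheaves $F$ depend on at most
\[
\ext^1(F_1,F_1)+\ext^1(F_2,F_2)+\ext^1(F_2,F_1)=D+\chi(F_1,F_2)+O(1)
\]
parameters. Let $r_i,\nu_i,\delta_i$ be the invariants of $F_i$ and
$\xi=\nu_2-\nu_1$. Then
\begin{gather*}
-\frac{\chi(F_1,F_2)}{r_1r_2}
=\delta_1+\delta_2-\frac{\xi^2}2+\frac{\xi\cdot K}2-\chi(\O),\\
\delta=\frac{r_1}r\delta_1+\frac{r_2}r\delta_2-\frac{r_1r_2}{2r^2}\xi^2 .
\end{gather*}
By the Bogomolov inequality and the Hodge index theorem, the numbers
$\delta_1$, $\delta_2$, $-\xi^2$ and $-\xi^2/4+\xi\cdot K/2$ are bounded below.
Therefore $-\chi(F_1,F_2)\ge\delta-O(1)$.

For $m\gg0$ the complement of the $\mu$-stable locus thus has dimension at most
$D-2$. By \ref{large}, $\U$ is irreducible of dimension $D$ and generically
smooth. So it is Cohen--Macaulay and reduced. Both spaces of sections equal the
space of sections on the $\mu$-stable locus.
\end{proof}

\begin{lemma}\label{weight}
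Let $\varphi\in H^0(\U,\Theta)$, and let $0\to F_1\to F\to F_2\to0$ be an exact
sequence of nonzero sheaves such that $F$ and $F_1\oplus F_2$ lie in $\U$.
\begin{enumerate}
\item[(i)] If $\chi(F_1)>n\rk F_1$, then $\varphi(F)=0$.
\item[(ii)] If $\chi(F_1)=n\rk F_1$ and $\varphi(F_1\oplus F_2)=0$, then
$\varphi(F)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Multiplying the extension class by $s\in\C$ gives a family in $\U$ on which
$\Theta$ is constant, so that $\varphi$ becomes a polynomial $f(s)$. Put
$r_i=\rk F_i$. The scalars $u^{r_2}$ on $F_1$ and $u^{-r_1}$ on $F_2$ give an
isomorphism of determinant one between the members $s$ and $u^rs$. It acts on
$\det R\Gamma$ by $u^{r(\chi(F_1)-nr_1)}$. Hence $f$ is homogeneous of degree
$nr_1-\chi(F_1)$.
\end{proof}

\subsection{Elementary modifications}\label{modif}

For a torsion-free sheaf $F$, let $\pi:\P(F)\to X$ be the space of
one-dimensional quotients of the fibres at the points where $F$ is locally
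free. On $\P(F)$ we have the tautological sequence
$0\to\SS\to\pi^*F\to\Q\to0$, and we put
\[
\CC=\pi^*K\otimes\Q\otimes\SS^\vee .
\]
Twists $(j)$ always refer to $\O(j)$ on $X$. A \emph{configuration} is a
sequence $p=(p_1,\dots,p_k)$ of points of $\P(F)$ over distinct points of $X$.
We denote by $F_p$ the kernel of $F\to\bigoplus\Q_{p_i}$. Each $p_i$ is a linear
form on $H^0(F)$ with values in $\Q_{p_i}$. The points of any dense open subset
of $\P(F)$ span $H^0(F)^\vee$.

\begin{lemma}\label{local}
Let $G$ be a good vector bundle and $p$ a configuration. Then $G_p$ is good.
The map from its deformations with fixed determinant to the deformations of its
completed stalks at the singular points is formally smooth.
\end{lemma}

\begin{proof}
The sheaf $\mathcal End_0(G_p)$ has finite colength in $\mathcal End_0(G)$, so
its $H^2$ vanishes. The local-to-global spectral sequence shows that
$\Ext^2(G_p,G_p)_0=0$ and that $\Ext^1(G_p,G_p)_0$ surjects onto
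$H^0(\mathcal Ext^1(G_p,G_p))$. Thus the source of our map is smooth and its
differential is surjective.
\end{proof}

Consider one point $q\in\P(G)$ over $z\in X$, and let $x,y$ be coordinates at
$z$. The stalk of $G_q$ is $\m_z\oplus\O^{r-1}$. Its versal deformation is the
cokernel of
\[
(x-x_0,\ y-y_0,\ s_1,\dots,s_{r-1}):\O\lra\O^{r+1}.
\]
So near $G_q$ the sheaves that are not locally free form the smooth locus
$s_1=\dots=s_{r-1}=0$, and they are again of the form $G'_{q'}$. We have
canonically
\[
\mathcal Ext^1(G_q,G_q)=K_z^{-1}\otimes\Q_q^{-1}\otimes(G_q/\m_zG_q).
\]
The directions $x_0,y_0$ correspond to the kernel of the surjection
$G_q/\m_zG_q\to\SS_q$. Hence \emph{the conormal bundle of this locus pulls
back to $\CC$ on $\P(G)$}.

For a representation $W$ of $\GL_r$ and a vector bundle $F$ of rank $r$, let
$W(F)$ be the associated bundle.

\begin{lemma}\label{special}
Let $G$ be a good vector bundle of rank $r$ and determinant $L$, and $p$ a
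configuration over a finite set $Z$, with $\delta(G_p)\ge\delta_0$. Near each
$z\in Z$ choose a frame of $G$ in which
$G_p=\m_zb_1\oplus\O b_2\oplus\dots\oplus\O b_r$. Let $e_z\in\mathfrak{gl}_r$
send $b_1$ to $b_2$ and kill the other $b_i$. Let $B$ be a line bundle, and
suppose that $H^0(W(F)\otimes B)\ne0$ for the general sheaf $F$ with the
invariants of $G_p$.

Then there is a nonzero $f\in H^0(W(G)\otimes B)$ such that $e_z^df$ vanishes
to order at least $d$ at $z$, for all $z\in Z$ and $d\ge1$.
\end{lemma}

\begin{proof}
Let $T$ be the cokernel of $(x,y,s):R\to R^3$, where $R=\C[[x,y,s]]$. Then
$T/sT=\m_zb_1\oplus\O b_2$, after completion. By \ref{local} and Grothendieck's
existence theorem, $G_p$ has a deformation over $\C[[s]]$, with fixed
determinant, whose completed stalk at each $z$ is $T\oplus R^{r-2}$. The generic
fibre $F$ is a $\mu$-stable vector bundle, so $W(F)\otimes B$ has a nonzero
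section by semicontinuity. After multiplication by a power of $s$, this section
is regular outside $Z\times\{0\}$ and nonzero on the special fibre. Its
restriction to $X\setminus Z$ extends to a section $f$ of $W(G)\otimes B$.

Decompose $W$ under the group $\GL_2$ acting on $b_1,b_2$. On the punctured
spectrum of $R$ the line bundle $\det T$ is trivial, so $W(T\oplus R^{r-2})$
becomes a direct sum of sheaves $\Sym^jT$. The resolution
\[
0\lra\Sym^{j-1}R^3\lra\Sym^jR^3\lra\Sym^jT\lra0
\]
shows that $\Sym^jT$ has depth at least $2$. It is therefore equal to its module
of sections on the punctured spectrum. So the corresponding component of $f$
lies in $\bigoplus_i\m_z^i\,b_1^ib_2^{j-i}$. The operator $e_z^d$ kills the terms
with $i<d$, and the lemma follows.
\end{proof}

\subsection{The alternating forms of a section}

Call a torsion-free sheaf $F$ \emph{admissible} if it has rank $r$, determinant
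$L$, spread at most $\ell$, no higher cohomology, and if $V=H^0(F)$ has dimension
$N+k$ with $k\ge0$. For a configuration $p$ of $k$ points, $F_p$ lies in $\U$,
and the fibre of $\Theta$ at $F_p$ is
$(\det V)^{-1}\otimes\bigotimes\Q_{p_i}$. Fix $\varphi\in H^0(\U,\Theta)$.

\begin{proposition}\label{forms}
For an admissible vector bundle $F$ there is a unique element
$\omega_F=\omega_F(\varphi)$ of $\La^kV\otimes(\det V)^{-1}=\La^NV^\vee$ such
that
\begin{equation}\label{eq:omega}
\varphi(F_p)=\langle\omega_F,\,p_1\wedge\dots\wedge p_k\rangle
\end{equation}
for all configurations $p$. In a family of admissible sheaves over a smooth
base, with locally free general member, these forms extend to a regular section
$\omega$ satisfying \eqref{eq:omega} on the whole base.
\end{proposition}

\begin{proof}
The configurations form an open subset of $\P(F)^k$ whose complement has
codimension at least $2$. So $p\mapsto\varphi(F_p)$ is an element of
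$V^{\otimes k}\otimes(\det V)^{-1}$. It is alternating, since a permutation of
the $p_i$ preserves $F_p$ and changes the identification
$\det\bigoplus\Q_{p_i}=\bigotimes\Q_{p_i}$ by its sign. The same argument applies
to families of vector bundles.

Suppose that $\omega$ has a pole along a divisor of the base. The left side of
\eqref{eq:omega} is regular, so the leading coefficient of $\omega$ is killed by
all $p_1\wedge\dots\wedge p_k$. This is impossible, because these span
$\La^kV^\vee$.
\end{proof}

For a vector bundle $F$ of rank $r$ and determinant $L$, restriction of sections
to subschemes gives the \emph{evaluation map}
\[
\ev_F:\La^NH^0(F)\lra H^0(X^{[n]},\det F^{[n]})=H^0(X^{[n]},\L).
\]
Let $F$ be admissible and $p$ general. Then $h^0(F_p)=N$, and for $Z$ disjoint
from the singular points of $F_p$ the value $\theta(F_p,Z)$ is the determinant
of $H^0(F_p)\to H^0(F|_Z)$. Hence, up to a sign independent of
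$\lambda\in H^0(\L)^\vee$,
\begin{equation}\label{eq:theta}
\omega_F(\SD\lambda)=\lambda\circ\ev_F .
\end{equation}

\begin{lemma}\label{wedge}
Let $0\to F_1\to F\to F_2\to0$ be an exact sequence of nonzero torsion-free
sheaves without higher cohomology. Suppose that $F$ is an admissible vector
bundle and that $F_1\oplus F_2$ has spread at most $\ell$. Put $V_i=H^0(F_i)$.
Let $0\le j\le N$ be such that $k'=\dim V_1-j$ and $k''=\dim V_2-(N-j)$ are
nonnegative. Then $\omega_F$ vanishes on $\La^jV_1\wedge\La^{N-j}V$ in each of
the following cases:
\begin{enumerate}
\item[(i)] $j>n\rk F_1$;
\item[(ii)] $j=n\rk F_1$, and $\varphi$ vanishes at
$(F_1)_{p'}\oplus(F_2)_{p''}$ for general configurations $p',p''$ of $k'$ and
$k''$ points.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $k'+k''=k$. Under $\La^NV\simeq\La^kV^\vee$ the given subspace
corresponds to $\La^{k'}V^\vee\wedge\La^{k''}V_2^\vee$. It is thus spanned by the
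wedges of the configurations $p=(p',p'')$, with $p'$ general in $\P(F)^{k'}$ and
$p''$ general in $\P(F_2)^{k''}$. By restriction $p'$ gives a general
configuration for $F_1$, and there is an exact sequence
\[
0\lra(F_1)_{p'}\lra F_p\lra(F_2)_{p''}\lra0
\]
with $\chi((F_1)_{p'})=j$. Now apply \ref{weight}.
\end{proof}

\section{The Evaluation Map}

\subsection{The affine plane}

Assume $n\ge1$ and let $R=\C[x,y]$. Exterior powers are taken over $\C$. Let
\[
\ev:\La^N(R^r)\lra R^{\otimes n}
\]
send $\sigma_1\wedge\dots\wedge\sigma_N$ to the determinant of the $N\times N$
matrix of values of the $\sigma_i$ at $n$ points. Let $D(R)$ be the span of the
wedges
\[
u_0a\wedge\dots\wedge u_na\wedge\sigma_1\wedge\dots\wedge\sigma_{N-n-1},
\qquad u_i\in R,\quad a,\sigma_i\in R^r .
\]

\begin{proposition}\label{plane}
The kernel of $\ev$ is $D(R)$.
\end{proposition}

\begin{proof}
The values of $u_0a,\dots,u_na$ at $n$ points are linearly dependent, so
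$D(R)\subset\ker\ev$. Put $\Gamma=\La^N(R^r)/D(R)$. We will compare $\Gamma$ with
a space of semi-invariants of matrices.

\emph{Step 1: relations in $\Gamma$.} The Lie algebra $\mathfrak{gl}_r(R)$ acts
on $\La^N(R^r)$ by derivations and preserves $D(R)$. The basis $b_1,\dots,b_r$ of
$R^r$ decomposes $\La^N(R^r)$ into weight spaces $\bigotimes_i\La^{n_i}R$. All of
them lie in $D(R)$, except the one with $n_1=\dots=n_r=n$. So $\Gamma$ is spanned
by the classes $\langle U_1|\dots|U_r\rangle$ with $U_i\in\La^nR$.

For $f\in R$ let $\tau(f)$ be the action of $fE_{11}$ on $\Gamma$. These
operators commute, and
\begin{equation}\label{eq:r1}
\tau(f)\langle w_1\wedge\dots\wedge w_n|\cdots\rangle
=\sum_i\langle w_1\wedge\dots\wedge fw_i\wedge\dots\wedge w_n|\cdots\rangle .
\end{equation}
Applying $fE_{j1}$, $j\ge2$, to a wedge with factors $w_0b_1,\dots,w_nb_1$, we get
\begin{equation}\label{eq:r2}
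\sum_i(-1)^i\langle w_0\wedge\dots\widehat{w_i}\dots\wedge w_n|\cdots|
fw_i\wedge U|\cdots\rangle=0
\end{equation}
for $U\in\La^{n-1}R$, where $fw_i\wedge U$ stands in place $j$.

\emph{Step 2: a map from semi-invariants to $\Gamma$.} Let $\Sigma$ be the space
of polynomial functions of two $n\times n$ matrices $B_1,B_2$ and a vector
$v\in\C^n$ that transform under $\GL_n$ by $\det^r$. By the first fundamental
theorem, $\Sigma$ is spanned by the functions
\[
\prod_j\tr f_j\cdot\prod_{i=1}^r\det(w_{i1}v,\dots,w_{in}v),
\]
where the $f_j$ and $w_{il}$ are words in $B_1,B_2$. Write $\bar w\in R$ for the
commutative image of a word. We claim that there is a linear map
$\kappa:\Sigma\to\Gamma$ sending this function to
\[
\prod_j\tau(\bar f_j)\,
\langle\bar w_{11}\wedge\dots\wedge\bar w_{1n}|\dots|
\bar w_{r1}\wedge\dots\wedge\bar w_{rn}\rangle .
\]

As in \cite{Pr}, we polarize. It suffices to consider relations among the
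multilinear expressions in $k$ matrices and $N$ vectors, where each matrix is
labelled $x$ or $y$ for the purpose of computing $\kappa$. Give each vector an
output, each matrix an input and an output, and each of the $r$ determinants $n$
inputs. An expression is then a \emph{diagram}, that is, a bijection between the
$k+N$ outputs and the $k+N$ inputs. Let $Y$ be the vector space with the outputs
as basis. The diagrams form a basis of the multilinear part of
$Y^{\otimes(k+N)}$, whose factors are indexed by the inputs. We number the inputs
of the first determinant $1,\dots,n$.

Both the function and the proposed value of $\kappa$ are alternating in the inputs
of each determinant. So we need only consider relations
$\rho\in(\La^nY)^{\otimes r}\otimes Y^{\otimes k}$. Evaluation on matrices of rank
one shows that $\rho$ is killed by $g^{\otimes(k+N)}$ for every linear map
$g:Y\to\C^n$. Thus $\rho$ lies in the sum of the $\GL(Y)$-isotypic components
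whose partitions have more than $n$ rows.

Put $T=\La^nY\otimes Y^{\otimes(k+N-n)}$. For an input $s>n$ let $\alpha_s$ be
the antisymmetrizer on $\{1,\dots,n,s\}$. We show, by a variant of Kostant's
Casimir argument, that $\rho\in\sum_s\alpha_sT$. For the standard Hermitian
product, the orthogonal complement of $\sum_s\alpha_sT$ in $T$ is killed by every
$\alpha_s$. On this complement each sum of transpositions $J_s=\sum_{i\le n}(i\,s)$
is therefore the identity, and $J=\sum_sJ_s$ acts by $k+N-n$.

Now consider a summand $S_\eta Y\subset\La^nY\otimes S_\zeta Y$ of $T$, where
$|\zeta|=k+N-n$ and $\eta$ is obtained from $\zeta$ by adding boxes in the rows
$i_1<\dots<i_n$. The sum of all transpositions acts on an isotypic component by
the sum of the contents of its boxes. Hence $J$ acts on this summand by
\[
\sum_{l=1}^n\bigl(\zeta_{i_l}-(i_l-l)\bigr).
\]
This equals $|\zeta|$ only if $\eta$ has at most $n$ rows. So all the components
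with more than $n$ rows lie in $\sum_s\alpha_sT$, as required.

It remains to check that $\kappa$ kills $\alpha_s$ applied to a diagram. Detach
the outputs joined to $1,\dots,n,s$, and follow the strand starting at the input
$s$. It passes through a possibly empty word $f$. If it ends in another
determinant, all $n+1$ detached outputs are words applied to vectors, and the
required identity is \eqref{eq:r2}. Otherwise it ends at one of the detached
outputs, the other $n$ are words applied to vectors, and the required identity is
\eqref{eq:r1}. So $\kappa$ is well defined.

\emph{Step 3: commuting matrices.} Suppose that $\Phi\in\Sigma$ lies in the ideal
generated by the entries of $[B_1,B_2]$. Then $\Phi$ is obtained by substituting
$B_3=[B_1,B_2]$ in a polynomial that is linear in a third matrix $B_3$. By
reductivity this polynomial can be chosen semi-invariant. Expanding it in traces
and determinants, we see that $\kappa(\Phi)=0$, because $R$ is commutative.

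Finally let $c\in\ker\ev$. Modulo $D(R)$ we may assume that $c$ has weight
$(n,\dots,n)$. Lifting monomials to words gives a combination $\Phi\in\Sigma$ of
products of determinants such that $\kappa(\Phi)$ is the class of $c$. For
diagonal $B_1,B_2$ and $v=(1,\dots,1)$ we have $\Phi=\pm\ev(c)=0$.

Consider the scheme defined by $[B_1,B_2]+v\xi=0$, where $\xi$ is a covector. The
function $\Phi$ vanishes at all its points. Indeed, if $v$ is not cyclic, every
determinant vanishes. If $v$ is cyclic, then $\xi=0$ \cite[\S2.1]{GG}, and
$(B_1,B_2,v)$ represents a point of $(\C^2)^{[n]}$, in which the reduced
subschemes are dense. By the theorem of Gan and Ginzburg \cite[\S1.1]{GG}, this
scheme is reduced. So $\Phi$ lies in its ideal. Setting $\xi=0$, we find that
$\Phi$ lies in the ideal of $[B_1,B_2]$. Hence $\kappa(\Phi)=0$, that is,
$c\in D(R)$.
\end{proof}

\subsection{Projective surfaces}

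The next two propositions are trivial for $n=0$, when $\ev$ is an isomorphism
between lines. We assume $n\ge1$ in the proofs.

\begin{proposition}\label{global}
Let $E$ be a vector bundle of rank $r$ and determinant $L_0$. For $d\gg0$, and
then for $m\gg0$, the following hold.
\begin{enumerate}
\item[(i)] The kernel of $\ev_{E(m)}$ is spanned by the wedges having $n+1$
factors in $a\cdot H^0(\O(m-d))$ for some $a\in H^0(E(d))$.
\item[(ii)] The space $\La^NH^0(E(m))$ is spanned by the wedges having $(r-1)n$
factors in $\sum_{i<r}a_i\cdot H^0(\O(m-d))$ for some
$a_1,\dots,a_{r-1}\in H^0(E(d))$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $g:X^N\to X^{(N)}$ be the map to the symmetric product. The bundle
$\O(1)^{\boxtimes N}$ descends to an ample bundle $\O(1)$ on $X^{(N)}$. Let
$\mathcal E$ be the alternating part of $g_*E^{\boxtimes N}$. Then
$H^0(\mathcal E(m))=\La^NH^0(E(m))$. We cover $X^{(N)}$ by open sets $U^{(N)}$,
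where $U=\operatorname{Spec}R$ is the complement of a divisor in some $|\O(j)|$ and
$E|_U$ is trivial. On these, $\mathcal E(U^{(N)})=\La^N(R^r)$.

The wedges in (i) span the image, on global sections after twisting by $m$, of a
morphism
\[
\Sym^{n+1}H^0(E(d))\otimes
g_*\bigl(\O(-d)^{\boxtimes(n+1)}\boxtimes E^{\boxtimes(N-n-1)}\bigr)
\lra\mathcal E .
\]
The images of these morphisms increase with $d$, since we can multiply $a$ by a
section of $\O(1)$ not vanishing on a given finite set. For $d\gg0$ they are thus
equal to a fixed subsheaf $\mathcal D$. Clearing denominators gives
$\mathcal D(U^{(N)})=D(R)$, defined as for the plane.

Evaluation is a morphism of sheaves $\mathcal E\to\iota_*L_0^{\boxtimes n}$, where
$\iota:X^n\to X^{(N)}$ sends $(z_i)$ to $r\sum z_i$. Its kernel is $\mathcal D$.
To check this we complete at a cycle, whose support has ideal $I\subset R$. The
image of $D(R)$ in $\La^N((R/I^j)^r)$ is $D(R/I^j)$. So the completions of
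$\mathcal E$, $\mathcal D$ and $\ev$ depend only on the rings $R/I^j$. These are
the same as for a finite subset of $\C^2$, and \ref{plane} applies. Now (i)
follows from Serre's vanishing theorem.

For (ii) we argue in the same way, with the wedges having $n$ factors that are
multiples of $a_i$ for each $i<r$. Over $U^{(N)}$ the image for $d\gg0$ is an
$\SL_r(\C)$-submodule of $\La^N(R^r)$ containing the zero weight space. Since $r$
divides $N$, every irreducible constituent has a nonzero vector of weight zero.
So the image is $\mathcal E$, and Serre's theorem gives (ii).
\end{proof}

\begin{proposition}\label{onto}
If $E=L_1\oplus\dots\oplus L_r$ is a sum of line bundles with determinant $L_0$,
then $\ev_{E(m)}$ is surjective for $m\gg0$.
\end{proposition}

\begin{proof}
Let $h:X^{[n]}\to X^{(n)}$ be the Hilbert--Chow morphism and
$\mathcal A_i=\det L_i^{[n]}$. We have
$H^0((h_*\mathcal A_i)(m))=\La^nH^0(L_i(m))$ (cf.\ \cite[\S3.2]{MO1}). So the
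image of $\ev_{E(m)}$ contains the image of the multiplication map
\[
\bigotimes_iH^0\bigl((h_*\mathcal A_i)(m)\bigr)\lra
H^0\bigl(h_*(\mathcal A_1\otimes\dots\otimes\mathcal A_r)(rm)\bigr)=H^0(\L).
\]
On $(\C^2)^{[n]}$ the sections of $(\det\O^{[n]})^r$ are spanned by products of
$r$ alternating polynomials. This is a consequence of Haiman's theorem
\cite[Corollary 3.8.3]{Ha}, cf.\ \cite{Ca}. Since the question is \'etale local,
$\bigotimes h_*\mathcal A_i\to h_*\bigotimes\mathcal A_i$ is surjective. We
conclude by Serre's theorem on $(X^{(n)})^r$, applied to the resulting surjection
from the exterior tensor product of the $h_*\mathcal A_i$ to a sheaf on the
diagonal.
\end{proof}

\section{Restriction to the Boundary}

\subsection{A vanishing theorem}

For $a\ge1$ let $W_a$ be the part of bidegree $(a+1,a)$ of the integral domain
\[
\C[b_1,\dots,b_r,b_1^*,\dots,b_r^*]\big/\bigl(\textstyle\sum b_ib_i^*\bigr).
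\]
It is a representation of $\GL_r$. The sequence
$0\to\Q^{-1}\to\pi^*F^\vee\to\SS^\vee\to0$ gives
\begin{equation}\label{eq:push}
\pi_*(\Q\otimes\Sym^a\CC)=W_a(F)\otimes K^a
\end{equation}
for every vector bundle $F$ of rank $r$. For $i\in\mathbb Z/r$ let
$e_i\in\mathfrak{gl}_r$ send $b_i$ to $b_{i+1}$ and kill the other $b_j$. It sends
$b_{i+1}^*$ to $-b_i^*$. For $w\ne0$ let $d_i(w)$ be the largest $d$ such that
$e_i^dw\ne0$.

\begin{lemma}\label{degree}
For every nonzero $w\in W_a$ we have $\sum_id_i(w)\ge a+2$.
\end{lemma}

\begin{proof}
The kernels of the $e_i^d$ are stable under the diagonal torus, so we may assume
that $w$ is a weight vector. Then $w=b^\alpha(b^*)^\beta P(y_1,\dots,y_r)$, where
$y_i=b_ib_i^*$, $|\alpha|=|\beta|+1$, and $P$ is a nonzero form of degree
$a-|\beta|$ on the hyperplane $\sum y_i=0$. The number $d_i$ is the degree in $s$
of the image under $\exp(se_i)$, so it is additive on products. Thus
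\[
\sum_id_i(w)=2|\beta|+1+\sum_id_i(P).
\]
Here $d_i(P)$ is the degree of $P$ in the direction
$\partial/\partial y_i-\partial/\partial y_{i+1}$. Any $r-1$ of these $r$
directions form a basis of the hyperplane. Hence
$\sum_id_i(P)\ge\frac r{r-1}\deg P$. If $\deg P>0$ the total is at least
$2|\beta|+2+\deg P\ge a+2$. If $\deg P=0$ it is $2a+1\ge a+2$.
\end{proof}

\begin{theorem}\label{vanish}
Let $c>0$. For $m\gg0$ the following holds for all $a\ge1$ and all integers
$\chi\le cm$: the general sheaf $F$ of rank $r$, determinant $L_0(rm)$ and Euler
characteristic $\chi$ satisfies $H^0(W_a(F)\otimes K^a)=0$.
\end{theorem}

\begin{proof}
Fix a good bundle $G$ of rank $r$ and determinant $L_0$. Trivialize $G$, $K$ and
$\O(1)$ on the complement $U$ of a divisor in some $|\O(j)|$. Clearing
denominators, we find an integer $\gamma>0$, independent of $a$ and $m$, and
injections
\[
W_a(G(m))\otimes K^a\lra W_a\otimes\O(m+\gamma a)
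\]
which on $U$ are multiplication by an invertible function.

We have $\chi(G(m))-\chi\ge rm^2A^2/2-O(m)$. Choose $\chi(G(m))-\chi$ general
points of $U$. Divide them into sets $Z_1,\dots,Z_r$ with
$|Z_i|=h^0(\O(m+4r\gamma))$ for $i<r$. Then
\[
|Z_i|\ge m^2A^2/2-O(m)\qquad\text{for all } i\le r.
\]
Let $p$ be the configuration given by the quotient $b_i^*$ at the points of $Z_i$.
Suppose that the assertion fails. We apply \ref{special} to $G(m)_p$, with
$e_z=e_i$ for $z\in Z_i$. This gives a nonzero
$f\in W_a\otimes H^0(\O(m+\gamma a))$ such that $e_i^df$ has multiplicity at least
$d$ at each point of $Z_i$. Put $d_i=d_i(f)$. By \ref{degree}, $\sum d_i\ge a+2$.

Let $s_i$ be the minimum of $|Z_i|$ and $h^0(\O(m))-2$. Through $s_i$ points of
$Z_i$ there pass infinitely many irreducible curves of $|\O(m)|$, because the
points are general. Take a nonzero coordinate of $e_i^{d_i}f$, and intersect its
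divisor with one of these curves not contained in it. We get
$d_is_i\le m(m+\gamma a)A^2$. For $m\gg0$, independently of $a$ and $\chi$, this
implies
\[
d_i\le\frac52+\frac a{10r}.
\]
If $a>4r$, we obtain $\sum d_i<a$, a contradiction. If $a\le4r$ and $i<r$, no
nonzero section of $\O(m+\gamma a)$ vanishes on $Z_i$, so $d_i=0$. Then
$\sum d_i=d_r\le2$, again a contradiction.
\end{proof}

\subsection{Lowering the second Chern class}

\begin{theorem}\label{descent}
There is a good vector bundle $G$ of rank $r$ and determinant $L_0$, with
$\delta(G)\ge\delta_0$, which has the following property for any fixed $\ell$ and
$m\gg0$. If $\varphi\in H^0(\U,\Theta)$ and $\omega_F(\varphi)=0$ for the general
sheaf $F$ with the invariants of $G(m)$, then $\varphi=0$.
\end{theorem}

\begin{proof}
Take $m_1\gg0$, and let $G_1$ be a very general bundle with determinant
$L_0(rm_1)$ and $\chi(G_1)=1$. By stability $H^2(G_1)=0$, so $G_1$ has a nonzero
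section. Since $\chi(G_1(N))=O(m_1)$, we can apply \ref{vanish} to $G_1(N)$.
Writing $\SS_1,\Q_1$ for the tautological bundles on $\P(G_1)$, we get from
\eqref{eq:push}
\begin{equation}\label{eq:base}
H^0\bigl(\P(G_1),\Q_1(N)\otimes\Sym^a\CC\bigr)=0\qquad\text{for all }a\ge1.
\end{equation}
We put $G=G_1(-m_1)$.

Let $m\gg0$ and $k_1=\chi(G(m))-N$. For $0\le k\le k_1$ let $\G_k$ be the stack of
good sheaves of rank $r$, determinant $L$ and Euler characteristic $N+k$. It is
smooth, and irreducible by \ref{large}. The same holds for the stack of pairs
consisting of a sheaf $F\in\G_k$ and a configuration $p$ of $k$ points. Let
$\varphi_k$ be the section $(F,p)\mapsto\varphi(F_p)$ on this stack. By hypothesis
$\varphi_{k_1}=0$, and by \ref{extend} it suffices to prove that $\varphi_0=0$.
Suppose that $\varphi_{k+1}=0$ and $\varphi_k\ne0$ for some $k$.

Let $\partial\subset\G_k$ be the locus of the sheaves $F_q$, where $F\in\G_{k+1}$
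is a vector bundle and $q\in\P(F)$. By \ref{modif} it is smooth and irreducible,
and its conormal bundle pulls back to $\CC$ on $\P(F)$. Since $\varphi_{k+1}=0$,
the section $\varphi_k$ vanishes over $\partial$, to some finite order $a\ge1$. Let
$F\in\G_{k+1}$ be general. We distinguish two cases.

\emph{Case 1: $\chi(F(-1))<0$.} The leading term of $\varphi_k$ is a nonzero
section of $(\Q\otimes\Sym^a\CC)\boxtimes\Q^{\boxtimes k}$ on the space of
configurations $(q,p)$. It extends to $\P(F)^{k+1}$. Hence
$H^0(W_a(F)\otimes K^a)\ne0$. But $\chi(F)<\chi(F)-\chi(F(-1))\le cm$, for a
constant $c$ independent of $m$ and $k$. This contradicts \ref{vanish}.

\emph{Case 2: $\chi(F(-1))\ge0$.} Here we use kernel bundles, as in the study of
syzygies \cite{La}. The sheaf $F$ specializes to $G(m)_p$, with $p$ a general
configuration of at most $h^0(G(m-1))$ points. These impose independent conditions
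on $H^0(G(m-1))$. So $G(m)_p$, and hence $F$, is $0$-regular. In particular $F$ is
globally generated and every $F_q$ is admissible.

By \ref{forms} the section $\omega$ is regular near all the points $F_q$, and by
\eqref{eq:omega} it vanishes to order exactly $a$ along $\partial$. Its leading
term is a nonzero morphism
\[
\La^N\V\lra\Sym^a\CC
\]
on $\P(F)$, where $\V$ is the kernel of $H^0(F)\otimes\O\to\Q$. Let $M_F$ be the
kernel of $H^0(F)\otimes\O_X\to F$. There is an exact sequence
\[
0\lra\pi^*M_F\lra\V\lra\SS\lra0 .
\]
The bundle $M_F(1)$ is globally generated, because the $0$-regular sheaf $F$ has a
linear presentation on the projective space containing $X$. Our morphism induces a
nonzero morphism on one of the graded pieces $\La^{N-j}\pi^*M_F\otimes\La^j\SS$
of $\La^N\V$. Therefore
\begin{equation}\label{eq:section}
H^0\bigl(\P(F),\La^j\SS^\vee\otimes\Sym^a\CC\otimes\O(N-j)\bigr)\ne0
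\end{equation}
for some $j\le\min(N,r-1)$. One value of $j$ serves for the general $F$.

The space in \eqref{eq:section} is $H^0(W(F)\otimes K^a(N-j))$ for a
representation $W$ of $\GL_r$. By \ref{special}, \eqref{eq:section} remains true
with $G(m)$ in place of $F$. On $\P(G(m))=\P(G_1)$ we have $\SS=\SS_1(m-m_1)$.
If $j=0$, multiplication by a nonzero section of $\Q_1$ contradicts
\eqref{eq:base}. If $j\ge1$, we use the inclusion
\[
\La^j\SS^\vee\otimes\O(-j)\ \subset\
\Q_1\otimes\pi^*\bigl(\La^{j+1}G_1^\vee\bigr)\bigl(-j(m-m_1+1)\bigr).
\]
For $m\gg0$ the right side embeds in a direct sum of copies of $\Q_1$. This again
contradicts \eqref{eq:base}.
\end{proof}

\section{The Duality Isomorphism}

\subsection{Proof of Theorem \ref{main}}

We make the following choices, in this order and before choosing $m$.
\begin{enumerate}
\item Take $G$ as in \ref{descent}.
\item Take $d$ as in \ref{global} for $G$, such that $G(d)$ is globally generated
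and has no higher cohomology. Put
\[
E=\O(-d)^{r-1}\oplus L_0((r-1)d).
\]
\item Take $d'$ as in \ref{global} for $E$, such that $E(d')$ is globally
generated.
\item Take $\ell$ bounding the spread of $E$ and of all the sheaves
$\O(-d')\oplus E'$, where $E'$ is a torsion-free cokernel of an injection
$\O(-d')\to E$. This is possible because $E'$ has fixed degree and
$\mu_{\min}(E')\ge\mu_{\min}(E)$.
\end{enumerate}
Let $m\gg0$. By \ref{extend} we identify $H^0(M,\Theta)$ with $H^0(\U,\Theta)$.
The bundle $E(m)$ is admissible.

\emph{Injectivity.} If $\SD\lambda=0$, then $\lambda\circ\ev_{E(m)}=0$ by
\eqref{eq:theta}. So $\lambda=0$ by \ref{onto}.

\emph{Surjectivity.} Let $\varphi\in H^0(\U,\Theta)$. We first show that
$\omega_{E(m)}(\varphi)$ vanishes on the kernel of $\ev_{E(m)}$. We may assume
$n\ge1$. A general $a\in H^0(E(d'))$ defines a subsheaf $\O(m-d')\subset E(m)$
with torsion-free quotient. By \ref{wedge}(i), with $j=n+1$, the form
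$\omega_{E(m)}$ kills every wedge having $n+1$ factors in $a\cdot H^0(\O(m-d'))$.
By continuity this holds for all $a$, and these wedges span the kernel by
\ref{global}(i).

Thus $\omega_{E(m)}(\varphi)$ factors through $\ev_{E(m)}$. By \eqref{eq:theta},
after subtracting an element of the image of $\SD$, we may assume that
$\omega_{E(m)}(\varphi)=0$. This means that $\varphi$ vanishes at all the sheaves
$E(m)_p$ in $\U$. We will show that $\varphi=0$.

Let $G'$ be general with the invariants of $G$, and put $F=G'(m)$. The bundles
$G(d)$ and $G(m)$ have no higher cohomology, so their sections extend to nearby
bundles. Hence $G'(d)$ is globally generated, and the conclusion of
\ref{global}(ii) holds for $G'$ with the same $d$ and $m$. General sections
$a_1,\dots,a_{r-1}$ of $G'(d)$ give an exact sequence
\[
0\lra F_1=\O(m-d)^{r-1}\lra F\lra F_2=I_T\otimes L_0(m+(r-1)d)\lra0 ,
\]
where $T$ is finite and reduced by Kleiman's transversality theorem. For general
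configurations $p',p''$, the sheaf $(F_1)_{p'}\oplus(F_2)_{p''}$ is of the form
$E(m)_p$. So \ref{wedge}(ii) applies with $j=(r-1)n$. It shows that $\omega_F$
kills every wedge having $(r-1)n$ factors in $\sum a_i\cdot H^0(\O(m-d))$. By
continuity this holds for all $a_1,\dots,a_{r-1}$, and therefore $\omega_F=0$.
Theorem \ref{descent} now gives $\varphi=0$. \qed

\subsection{Proof of Corollary \ref{cor}}

The evaluations at the points $Z$ span $H^0(\L)^\vee$, and $\SD$ sends them to the
sections $\theta(-,Z)$. The bundle $\det\O^{[n]}$ is ample relative to the
Hilbert--Chow morphism, and $K_{X^{[n]}}$ is pulled back from $X^{(n)}$. So
$\L\otimes K_{X^{[n]}}^{-1}$ is ample for $t\gg0$, and $h^0(\L)=\chi(\L)$ by
Kodaira vanishing. Finally, $X^{[0]}$ is a point and $(X^{[1]},\L)=(X,L)$. \qed

\end{document}
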